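\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
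\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Noether--Lefschetz cycles and Griffiths groups]{Noether--Lefschetz cycles and Griffiths groups of one--parameter families of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X \to S$ be a family of surfaces with $p_g=1$ and non--constant periods over a curve, defined over any algebraically closed field of characteristic zero. We prove that if a smooth compactification of $X$ has a non--zero holomorphic three--form, then the curves that appear in the fibers at the Noether--Lefschetz points generate a subgroup of infinite rank of its Griffiths group. The same holds for all fiber powers of $X$, with a lower bound for the rank whose exponent is optimal. The family need not be generic or modular; in particular the results apply over $\overline{\Q}$.
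\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a variation of Hodge structure of weight two with $h^{2,0}=1$ over a curve, Garc\'ia \cite{Garcia} has shown that the degrees of the Noether--Lefschetz loci are the coefficients of the holomorphic part of a modular form. When the variation comes from a family of surfaces, each point so counted carries an algebraic cycle on the total space. In this paper we ask how many of these cycles are independent modulo algebraic equivalence. Over a modular curve they are the complex multiplication cycles, and Schoen \cite{Schoen} found that they can generate a group of infinite rank. We show that this happens for arbitrary families, where there are no Hecke operators and the Noether--Lefschetz fibers need not have complex multiplication.

\subsection{Main results}
Let $k$ be an algebraically closed field of characteristic zero, $S$ a smooth connected curve over $k$, and
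$$
f: X \to S
$$
a smooth projective morphism whose fibers are connected surfaces. We write $(\cH,\nabla)$ for the second relative de Rham cohomology with its Gauss--Manin connection, and set $\cL=f_*\Omega^2_{X/S} \subset \cH$. The following is assumed throughout.

\begin{hypothesis}\label{hyp}
The fibers of $f$ have geometric genus $p_g=1$, and the period map is not constant; that is, the line bundle $\cL$ is not stable under $\nabla$.
\end{hypothesis}

Examples are the non--isotrivial families of K3 surfaces and of abelian surfaces.

Fix $r \geq 1$. Let $X^r$ be the $r$--th fiber power of $X$ over $S$, and let $Y$ be any smooth projective variety containing $X^r$ as a dense open subset. Thus $\dim Y=2r+1$. We denote by $\Griff_r(Y)$ the Griffiths group with rational coefficients: the space of homologically trivial $r$--cycles on $Y$ modulo algebraic equivalence.

\begin{theorem}\label{thm:main}
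If $H^0(Y,\Omega_Y^{2r+1}) \neq 0$, then $\Griff_r(Y)$ is infinite--dimensional.
\end{theorem}

The cycles responsible for this are explicit. A \emph{Noether--Lefschetz pair of norm $m>0$} is a pair $(s,\xi)$ with $s \in S(k)$ and $\xi \in \NS(X_s)$, such that $\xi^2=-2m$ and $\xi$ is orthogonal to the restriction of every line bundle on $X$. It defines an $r$--cycle
$$
Z(s,\xi)=\xi \times \cdots \times \xi \quad \text{on } X_s^r \subset Y,
$$
well defined up to algebraic equivalence. Let
$$
G(m) \subseteq \Griff_r(Y)
$$
be the space of homologically trivial linear combinations of the cycles $Z(s,\xi)$, for $(s,\xi)$ of norm $m$. Theorem \ref{thm:main} follows from the next result.

\begin{theorem}\label{thm:rank}
If $H^0(Y,\Omega_Y^{2r+1}) \neq 0$, then there are a positive integer $m_0$, a prime $p$ and a constant $c>0$ such that
$$
\dim_\Q G(p^{2n}m_0) \geq c\,p^n \quad \text{for all sufficiently large } n.
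$$
In particular $\dim_\Q \sum_{m \leq T} G(m) \gg T^{1/2}$ as $T \to \infty$.
\end{theorem}

\begin{corollary}\label{cor}
The space $\Griff_r(Y)$ is infinite--dimensional in the following cases.
\begin{enumerate}
\item[(i)] $r=1$, and $Y$ is a smooth projective threefold of Kodaira dimension one with $p_g(Y)>0$ whose Iitaka fibration is not birationally isotrivial.
\item[(ii)] $Y$ is a smooth projective compactification of $\mathcal{E}_1^r \times_S \mathcal{E}_2^r$ with $p_g(Y)>0$, where $\mathcal{E}_1$ and $\mathcal{E}_2$ are elliptic schemes over $S$, not both isotrivial.
\end{enumerate}
\end{corollary}

Case (ii) includes the Kuga--Sato varieties of non--congruence subgroups of $\mathrm{SL}_2(\Z)$ in every even weight $\geq 4$ in which there is a non--zero cusp form.

\begin{remark}
The condition on $Y$ excludes few families. Let $\overline{S}$ be the smooth completion of $S$, of genus $g$, and suppose that the local monodromies are unipotent. Then $H^0(Y,\Omega_Y^{2r+1})=H^0(\overline{S},\Omega^1_{\overline{S}} \otimes \overline{\cL}^{\,r})$, where $\overline{\cL}$ is the canonical extension of $\cL$ \cite[Thm. 2.6]{Kollar}. Since $\deg \overline{\cL}>0$, this gives
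$$
p_g(Y)=r \deg \overline{\cL}+g-1.
$$
So the theorems apply unless $r=1$, $g=0$ and $\deg \overline{\cL}=1$. Some condition is necessary: for a general pencil of quartic surfaces the threefold $Y$ is rational and $\Griff_1(Y)=0$.
\end{remark}

\begin{remark}
The exponent in the first bound of Theorem \ref{thm:rank} cannot be improved in this generality. If $X$ is the square of the universal elliptic curve over a modular curve, there are only $O(m^{1/2+\epsilon})$ pairs of norm $m$.
\end{remark}

\begin{remark}
We detect the cycles by a $p$--adic Abel--Jacobi map and prove nothing about their images in the complex intermediate Jacobian. Nor do we address the modularity problem for $h^{2,0}>1$ raised in \cite{Garcia}.
\end{remark}

\subsection{Relation with other works}
The modularity results of \cite{Garcia, EGT} concern the Noether--Lefschetz locus of a given norm as a whole; see \cite{GT} for a survey and \cite{Du} for Heegner cycles on Kuga--Sato varieties. Our results concern the individual cycles.

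Griffiths \cite{Griffiths} showed that homological and algebraic equivalence differ. Infinite rank was proved by Clemens \cite{Clemens} for quintic threefolds, by Nori \cite{Nori} for abelian threefolds, and by Voisin \cite{Voisin}, using Noether--Lefschetz loci, for non--rigid Calabi--Yau threefolds. These theorems hold for the very general member of a family. They give no information about a specified variety, for instance one defined over $\overline{\Q}$.

The closest earlier results are those of Schoen \cite{Schoen} on elliptic modular threefolds, of Besser \cite{Besser} on abelian surfaces over Shimura curves, and of Bertolini, Darmon, Lilienfeldt and Prasanna \cite{BDLP} on generalized Heegner cycles. They all use complex multiplication. As far as I know, Theorem \ref{thm:main} is new for families of K3 surfaces that are not modular.

Our method is modelled on that of Bertolini, Darmon and Prasanna \cite{BDP, BDP2}, who computed $p$--adic Abel--Jacobi images of generalized Heegner cycles and used them to detect classes in Griffiths groups. Burungale \cite{Burungale} proved non--triviality results for those cycles in anticyclotomic towers. The measure in Section \ref{sec:ranks} plays the role of the anticyclotomic $p$--adic $L$--function. The point of the present paper is that such a measure exists for every family satisfying Hypothesis \ref{hyp}, and that its non--vanishing follows from the complex monodromy. We also use the canonical coordinates of Dwork and of Deligne--Illusie \cite{DeligneIllusie}, and the theorem of Berthelot and Ogus \cite{BO} on lifting line bundles, which Maulik and Poonen \cite{MP} applied to Noether--Lefschetz loci.

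\subsection{Strategy of proof}
We start from one Noether--Lefschetz pair $(s_0,\xi_0)$ and choose a $p$--adic model for which $X_{s_0}$ has ordinary reduction. The residue disk of $s_0$ has a multiplicative coordinate $q$, and each root of unity $\zeta$ of order $p^n$ gives a pair $(s_\zeta,\xi_\zeta)$ that reduces to $(s_0,p^n\xi_0)$.

A holomorphic form of top degree on $Y$ defines a $p$--adic invariant of cycles that vanishes on algebraically trivial ones. Its value on the normalized cycle at $s_\zeta$ is $F(\zeta)$, where
$$
dF=(\log q)^r\, g(q)\, \frac{dq}{q}
$$
and $g$ is a bounded function on the disk. If $g$ were constant, the periods of the family would satisfy an algebraic relation, which we rule out by a highest weight argument for the monodromy group. Since a non--zero bounded function has finitely many zeros, it then follows that the numbers $F(\zeta)$ span a space of dimension $\gg p^n$.

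\section{Periods of families of surfaces over a curve}

This section contains the part of the proof that takes place over $\C$. We write $\cF^\bullet$ for the Hodge filtration of $\cH$ and $Q$ for the cup product, so that $\cF^2=\cL$ and $\cF^1=\cL^\perp$.

\subsection{Change of base field}

\begin{lemma}\label{lemma:base_change}
The spaces $\Griff_r(Y)$ and $G(m)$ do not change under an extension $k \subset k'$ of algebraically closed fields.
\end{lemma}

\begin{proof}
A cycle, a line bundle, a pair $(s,\xi)$ or an algebraic equivalence defined over $k'$ spreads out over a smooth connected $k$--variety. Specializing at a general $k$--point gives an object of the same kind over $k$. Intersection numbers and cohomology classes are preserved, and a cycle is algebraically equivalent over $k'$ to its specialization.
\end{proof}

Our data are defined over the algebraic closure of a finitely generated field. So we may assume that $k=\C$, and later we may pass to a $p$--adic field.

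\subsection{Transversal pairs}
Let $t$ be a local coordinate at $s$ and $\omega$ a local generator of $\cL$. We call a Noether--Lefschetz pair $(s,\xi)$ \emph{transversal} if
$$
Q(c_1(\xi),\nabla_{d/dt}\,\omega)(s) \neq 0.
$$
The next lemma is Green's density argument \cite[\S 5.3.4]{VoisinII}.

\begin{lemma}\label{lemma:transversal}
Infinitely many points $s \in S(\C)$ belong to a transversal pair.
\end{lemma}

\begin{proof}
Let $\mathbb{V} \subset R^2f_*\Q$ be the orthogonal complement of the classes of line bundles on $X$. It is a polarized variation of Hodge structure whose $(2,0)$--part is $\cL$. By Hypothesis \ref{hyp}, every disk in $S$ contains a point $s$ at which $\nabla_{d/dt}\,\omega$ has non--zero $(1,1)$--component. Choose a real class $v$ of type $(1,1)$ in $\mathbb{V}_s \otimes \mathbb{R}$ that pairs non--trivially with this component, and extend it to a flat section. The holomorphic function $Q(v,\omega)$ has a simple zero at $s$. For rational $v'$ close to $v$, the function $Q(v',\omega)$ therefore has a simple zero $s'$ in the disk. At $s'$ the class $v'$ has type $(1,1)$, so a multiple of it is a divisor class.
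\end{proof}

\subsection{A relation that periods cannot satisfy}

\begin{proposition}\label{prop:monodromy}
Suppose that $\cL$ has a global generator $\omega$, and let $\eta \neq 0$ be a holomorphic one--form on $S$. Let $e$ and $x$ be horizontal sections of $\cH$ near a point of $S$ and put
$$
u=Q(e,\omega), \qquad w=Q(x,\omega).
$$
If $u \neq 0$, then $u^{r+2}\eta$ is not a constant multiple of $u\,dw-w\,du$.
\end{proposition}

\begin{proof}
After passing to a finite \'etale cover we may assume that the Zariski closure of the monodromy group is connected. Let $\cU$ be the space of functions $Q(v,\omega)$ on the universal cover $\tilde{S}$, where $v$ runs over the horizontal sections of $\cH$. It is a representation of $\pi_1(S)$.

We first show that $\cU$ is irreducible of dimension at least two. By \cite[Prop. 1.13]{DeligneFinitude} there is a decomposition of complex variations of Hodge structure
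$$
R^2f_*\C=\bigoplus_i \mathbb{S}_i \otimes W_i,
$$
where the local systems $\mathbb{S}_i$ are irreducible and the $W_i$ are constant. As $h^{2,0}=1$, the line bundle $\cL$ lies in the flat subbundle defined by $\mathbb{S}_i \otimes \lambda$, for some $i$ and some line $\lambda \subseteq W_i$. So $\cU$ is a non--zero quotient of the irreducible representation $\mathbb{S}_i^\vee$, hence isomorphic to it. Its dimension is not one, because $\cL$ is not stable under $\nabla$.

The Zariski closure $\mathbf{H}$ of the image of $\pi_1(S)$ in $\mathrm{GL}(\cU)$ is thus connected and reductive. Consider the linear map
$$
\Sym^{r+2}\cU \oplus \textstyle\bigwedge^2 \cU \to \Omega^1(\tilde{S})
$$
given by $u_1 \cdots u_{r+2} \mapsto u_1 \cdots u_{r+2}\,\eta$ and $u_1 \wedge u_2 \mapsto u_1\,du_2-u_2\,du_1$. It commutes with $\pi_1(S)$, so its kernel $\mathcal{K}$ is stable under $\mathbf{H}$. Hence
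$$
\Sigma=\{[v] \in \mathbb{P}(\cU) \ | \ (v^{r+2},b) \in \mathcal{K} \text{ for some } b\}
$$
is a closed $\mathbf{H}$--stable subset of $\mathbb{P}(\cU)$.

If the proposition fails, then $[u] \in \Sigma$. By Borel's fixed point theorem, $\Sigma$ then contains the line spanned by a highest weight vector $v$. Let $a$ be the weight of $v$ under the sum of the positive coroots. Then $a>0$, since $\dim \cU \geq 2$, and all weights of this cocharacter on $\cU$ are at most $a$. Projecting onto a weight space, we find $(v^{r+2},b) \in \mathcal{K}$ with $b$ of weight $(r+2)a$. The weights on $\bigwedge^2\cU$ are at most $2a$, so $b=0$. Thus $v^{r+2}\eta=0$ on $\tilde{S}$, which is absurd.
\end{proof}

\section{Noether--Lefschetz points in a $p$--adic disk}

From now on we fix $0 \neq \Omega \in H^0(Y,\Omega^{2r+1}_Y)$. In this section we choose the prime $p$ and construct the pairs of norm $p^{2n}m_0$.

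\subsection{Choice of a model}\label{subsec:model}
By Lemma \ref{lemma:transversal}, and because the cohomology of $Y$ is finite--dimensional, there are transversal pairs $(s_0,\xi_0),\ldots,(s_l,\xi_l)$ with distinct $s_i$ such that $Z(s_0,\xi_0)$ is homologous to a cycle
\begin{equation}\label{eq:Zprime}
Z'=\sum_{i=1}^l c_i\, Z(s_i,\xi_i), \qquad c_i \in \Q.
\end{equation}
We may assume that the norm $m_0$ of $(s_0,\xi_0)$ is an integer, and we represent each $\xi_i$ by a line bundle. Shrinking $S$ around the $s_i$, which can only make $G(m)$ smaller, we may assume that $S$ is affine and that $\cL$ has a generator $\omega$. Then
\begin{equation}\label{eq:Omega}
\Omega|_{X^r}=\eta \otimes \omega^{\otimes r}, \qquad 0 \neq \eta \in \Omega^1(S).
\end{equation}
Fix a function $t$ that is a local parameter at $s_0$.

We spread all of this out over a finitely generated subring $A \subset \C$, smooth over $\Z[1/2]$, together with finitely many line bundles on $X$ that generate the image of $\Pic(X)$ in $\NS(X_{s_0})$. After localizing $A$, the following hold.
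\begin{enumerate}
\item[(a)] $S$ is smooth over $A$, the sections $s_i$ are disjoint, and $t$ is a local parameter along $s_0$.
\item[(b)] $X \to S$ and $Y \to \mathrm{Spec}\,A$ are smooth and projective, and $X^r$ is open in $Y$.
\item[(c)] The Hodge cohomology sheaves of $X/S$ are locally free, the Hodge--de Rham spectral sequence degenerates, and $\omega$ generates $\cL$.
\item[(d)] $Q(c_1(\xi_0),\nabla_{d/dt}\,\omega)(s_0) \in A^\times$.
\end{enumerate}

The following argument is due to Katz and Ogus \cite{Ogus}; see \cite{BZ} for K3 surfaces.

\begin{lemma}\label{lemma:ordinary}
There are a prime $p$ and a homomorphism $A \to \overline{\mathbb{F}}_p$ such that zero is a slope of Frobenius on $H^2_\cris$ of the corresponding reduction of $X_{s_0}$.
\end{lemma}

\begin{proof}
Specializing at a closed point of $\mathrm{Spec}(A \otimes \Q)$ gives a surface with $p_g=1$ over a number field $E$. Let $b$ be its second Betti number and $\ell>2b$ a prime. Enlarge $E$ so that its Galois group acts trivially modulo $\ell$ on the torsion--free quotient of $H^2(\Z_\ell(1))$.

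Let $\mathfrak{p}$ be a prime of good reduction with residue field $\mathbb{F}_p$, $p \neq \ell$. Frobenius has the same trace $a_\mathfrak{p} \in \Z$ on crystalline and on $\ell$--adic $H^2$ \cite{KatzMessing}, and $|a_\mathfrak{p}| \leq bp$. If zero is not a slope, then $p$ divides $a_\mathfrak{p}$. The integer $a_\mathfrak{p}/p$ is then congruent to $b$ modulo $\ell$, and so equals $b$. If this happened for almost all such $\mathfrak{p}$, the semisimplification of $H^2(\Q_\ell(1))$ would be trivial, by Chebotarev's theorem. This contradicts the Hodge--Tate decomposition, since $p_g \neq 0$. Hence zero is a slope for infinitely many $\mathfrak{p}$, and almost all of these define a point of $\mathrm{Spec}\,A$.
\end{proof}

Let $\cO=W(\overline{\mathbb{F}}_p)$ and $K=\cO[1/p]$. As $A$ is smooth over $\Z$, we can lift the homomorphism of Lemma \ref{lemma:ordinary} to $A \to \cO$. We choose the lift so that a system of \'etale coordinates takes algebraically independent values; it is then injective. We base change everything to $\cO$ and keep the same notation. By Lemma \ref{lemma:base_change} it suffices to prove Theorem \ref{thm:rank} over $\Kbar$.

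Let $X_0$ be the special fiber of $X_{s_0}$. Let $R=\cO[[t]]$, and let $D=\{|t|<1\}$ be the residue disk of $s_0$, a rigid analytic space over $K$.

\subsection{A canonical coordinate}
Let $\phi$ be the lift of Frobenius to $R$ with $\phi(t)=t^p$. Crystalline cohomology gives a $\phi$--linear endomorphism $\Phi$ of $\cH_R=H^2_\dR(X_R/R)$ such that
\begin{equation}\label{eq:Phi}
\nabla_{d/dt} \circ \Phi=p\,t^{p-1}\,\Phi \circ \nabla_{d/dt}, \qquad \Phi(\cF^1_R) \subseteq p\,\cH_R.
\end{equation}
Modulo $t$ it is the Frobenius of $H^2_\cris(X_0/\cO)=\cH_R/t\cH_R$. The class $x_0=c_1(\xi_0)$ in this module lies in $\cF^1$ and satisfies $\Phi x_0=px_0$.

\begin{proposition}\label{prop:coordinate}
There are a horizontal section $e \in \cH_R$, a horizontal section $x$ of $\cH$ over $D$ with $x(0)=x_0$, and $q \in 1+tR$, such that $R=\cO[[q-1]]$ and
$$
u:=Q(e,\omega) \in R^\times, \qquad Q(x,\omega)=u \log q.
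$$
\end{proposition}

\begin{proof}
By Lemma \ref{lemma:ordinary} and the Dieudonn\'e--Manin classification, $\cH_R/t\cH_R$ contains a vector $e_0$, not divisible by $p$, with $\Phi e_0=e_0$. By \eqref{eq:Phi} it does not lie in $\cF^1$ modulo $p$. Since $\Phi^n(t\cH_R) \subseteq t^{p^n}\cH_R$, the images under $\Phi^n$ of any lift of $e_0$ converge $t$--adically to a lift $e$ with $\Phi e=e$. We have $\cH_R=\cF^1_R \oplus Re$, and $u$ is a unit by Serre duality.

For $y \in \cF^1_R$ write
$$
\Phi y=p\,(\Psi y+b(y)\,e), \qquad \Psi y \in \cF_R^1, \quad b(y) \in R.
$$
The map $\Psi$ is $\phi$--linear, and its reduction modulo $t$ fixes $x_0$. As above, $x_0$ has a lift $y \in \cF^1_R$ with $\Psi y=y$. Put $b=b(y)$. Then $b \in tR$, because $\Phi x_0=px_0$. The series
$$
\tau=\sum_{n \geq 0} p^{-n}\phi^n(b) \in tK[[t]]
$$
converges on $D$ and satisfies $p\tau=pb+\phi(\tau)$. Therefore $x=y+\tau e$ satisfies $\Phi x=px$.

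By \eqref{eq:Phi}, the derivatives $x'$ and $e'$ of $x$ and $e$ under $\nabla_{d/dt}$ satisfy $x'=t^{p-1}\Phi x'$ and $e'=pt^{p-1}\Phi e'$. Comparing orders of vanishing at $t=0$ shows that $x'=e'=0$.

Let $q=\exp(\tau) \in 1+tK[[t]]$. Then $\phi(q)/q^p=\exp(-pb) \in 1+ptR$, so $q \in 1+tR$ by the Dieudonn\'e--Dwork lemma. As $y \in \cF^1_R$, we have $Q(x,\omega)=u\tau=u\log q$. Differentiating this at $t=0$ and using \S\ref{subsec:model}(d) shows that $q'(0)=\tau'(0)$ is a unit. Thus $R=\cO[[q-1]]$.
\end{proof}

We use $q$ as the coordinate on $D$. For a root of unity $\zeta$ of $p$--power order, let $s_\zeta \in S(\cO[\zeta])$ be the point with $q=\zeta$. The special fiber of $X_{s_\zeta}$ is $X_0$.

\subsection{Lifting divisors}
For $L/K$ finite and $s \in D(L)$, the Berthelot--Ogus isomorphism $H^2_\cris(X_0/\cO) \otimes L \simeq H^2_\dR(X_s/L)$ is parallel transport from $s_0$ to $s$, and it respects Chern classes. By \cite[Thm. 3.8]{BO}, if it sends the class of a line bundle on $X_0$ into $\cF^1$, then a positive power of that line bundle lifts to $X_s$ over $\cO_L$. See also \cite[\S 4]{MP}.

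\begin{lemma}\label{lemma:lift}
If $\zeta$ has order $p^n$, then $(\xi_0|_{X_0})^{\otimes p^n}$ lifts to a line bundle $\xi_\zeta$ on $X_{s_\zeta}$. Its de Rham class is $p^n x(\zeta)$, and $(s_\zeta,\xi_\zeta)$ is a Noether--Lefschetz pair of norm $p^{2n}m_0$.
\end{lemma}

\begin{proof}
Write $\bar{\xi}=\xi_0|_{X_0}$. Since $\log \zeta=0$, we have $x(\zeta) \in \cF^1$. So $\bar{\xi}^{\otimes N}$ lifts to a line bundle $\mathcal{M}$ for some $N>0$. It remains to control the exponent.

Let $\hat{X}$ be the $p$--adic completion of $X_{s_\zeta}$ and $X_1$ its reduction modulo $p$. The ramification index of $K(\zeta)$ is at most $p^n$, so the $p^n$--th power map on $\cO_{X_1}^\times$ factors through $\cO_{X_0}^\times$. This gives a homomorphism
$$
\theta: \Pic(X_0) \to \Pic(X_1)
$$
whose composite with restriction, in either order, is the $p^n$--th power. The obstruction to lifting $\theta(\bar{\xi})$ to $\hat{X}$ lies in $H^2(\hat{X},1+p\cO_{\hat{X}})$. As $p$ is odd, the logarithm identifies this group with $H^2(\hat{X},\cO_{\hat{X}})$, which is torsion--free by \S\ref{subsec:model}(c). The obstruction is killed by $N$, because $\theta(\bar{\xi})^{\otimes N}=\mathcal{M}^{\otimes p^n}|_{X_1}$. So it vanishes, and the resulting line bundle is algebraic by Grothendieck's existence theorem.

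The formula for its class follows from the compatibility with Chern classes. The last assertion holds because intersection numbers can be computed on $X_0$.
\end{proof}

For $\zeta$ of order $p^n$ we define
\begin{equation}\label{eq:Zzeta}
Z_\zeta=p^{-nr}Z(s_\zeta,\xi_\zeta)-Z'.
\end{equation}
The restriction to the fibers of a class in $H^{2r}_\dR(Y)$ is horizontal, so its pairing with $x^{\otimes r}$ is constant on $D$. Thus $Z_\zeta$ is homologous to $Z(s_0,\xi_0)-Z'$, and so is homologically trivial.

\section{$p$--adic Abel--Jacobi invariants}

We now attach to $\Omega$ an invariant with values in $\Kbar/K$, and compute it on the cycles $Z_\zeta$. It is the Bloch--Kato logarithm of the Abel--Jacobi class, evaluated on $\Omega$ and taken modulo $K$.

\subsection{Definition of the invariant}
Let
$$
M=\ker\left(H^{2r+1}(Y_{\Kbar},\Q_p) \to H^{2r+1}(X^r_{s,\Kbar},\Q_p)\right).
$$
This does not depend on $s \in S(\Kbar)$, and it is a crystalline representation of $\Gal(\Kbar/K)$. The $K$--vector space $D_\cris(M)$ is the corresponding kernel in $H^{2r+1}_\dR(Y/K)$, and it contains $\Omega$.

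Let $L/K$ be a finite extension. It is totally ramified, so $D_\cris$ of a representation of $\Gal(\Kbar/L)$ is again a $K$--vector space. An extension of crystalline representations
$$
0 \to \Q_p(-r) \to E \to M \to 0
$$
of $\Gal(\Kbar/L)$ gives an exact sequence
$$
0 \to K \to D_\cris(E) \to D_\cris(M) \to 0.
$$
After tensoring with $L$ this is a strict exact sequence of filtered spaces, and the filtration on the first term jumps in degree $r$. Hence $\Omega$ has a unique lift $\Omega_{\mathrm{H}} \in F^{2r+1}D_\dR(E)$. It also has a lift $\Omega_\cris \in D_\cris(E)$, unique up to $K$. We define
$$
I(E)=\Omega_\cris-\Omega_{\mathrm{H}} \in L/K \subset \Kbar/K.
$$
This is $\Q_p$--linear in the class of $E$, and does not change when $L$ is enlarged.

A homologically trivial $r$--cycle $Z$ on $Y_L$ has an \'etale Abel--Jacobi class, which by Poincar\'e duality is an extension of $H^{2r+1}(Y_{\Kbar},\Q_p)$ by $\Q_p(-r)$. This class is additive in $Z$, depends only on $Z$ modulo rational equivalence, and is compatible with correspondences \cite[\S 9]{Jannsen}. We write $\AJ(Z)$ for its pullback to $M$. If $\AJ(Z)$ is crystalline, we put $I(Z)=I(\AJ(Z))$.

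\begin{lemma}\label{lemma:alg}
If $\AJ(Z)$ is crystalline and $Z$ is algebraically trivial over $\Kbar$, then $I(Z)=0$.
\end{lemma}

\begin{proof}
After enlarging $L$, the cycle $Z$ is rationally equivalent to $\Gamma_*\delta$, where $\delta$ is a homologically trivial divisor on a smooth projective curve $C$ and $\Gamma$ is a correspondence. Then $\AJ(Z)$ is a pullback along
$$
\Gamma^*: M \to H^1(C_{\Kbar},\Q_p)(-r),
$$
so it splits over $M_0=\ker \Gamma^*$. The filtration on $D_\dR$ of the target vanishes in degrees greater than $r+1$, and $2r+1>r+1$. Therefore
$$
\Omega \in D_\dR(M_0) \cap D_\cris(M)=D_\cris(M_0).
$$
The image of $\Omega$ under the splitting can then be taken for both $\Omega_\cris$ and $\Omega_{\mathrm{H}}$.
\end{proof}

\subsection{Local computation}
We use the crystalline comparison theorem for pairs in the following form. Let $B \subset Y$ be a closed immersion of smooth projective $\cO_L$--schemes, with special fibers $B_0 \subset Y_0$. Then:
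\begin{enumerate}
\item[(i)] the representation $H^i(Y_{\Kbar},B_{\Kbar};\Q_p)$ is crystalline;
\item[(ii)] its $D_\dR$ is the filtered space $H^i_\dR(Y_L,B_L)$, compatibly with the long exact sequence of the pair and with cup products, traces and Chern classes on $Y$ and $B$;
\item[(iii)] its $D_\cris$ is the image of the base change map in rigid cohomology
$$
H^i_\rig(Y_0,B_0/K) \to H^i_\rig(Y_0,B_0/L)=H^i_\dR(Y_L,B_L).
$$
\end{enumerate}
See \cite{Faltings, Beilinson} for the comparison theorem, and \cite{BO, Berthelot} for the identifications between crystalline, rigid and de Rham cohomology.

\begin{proposition}\label{prop:formula}
Define $g \in R$ by $u^r\eta=g\, dq/q$. There is a rigid analytic function $F$ on $D$, with coefficients in $K$, such that
\begin{equation}\label{eq:dF}
dF=(\log q)^r\, g(q)\,\frac{dq}{q}.
\end{equation}
For every root of unity $\zeta$ of $p$--power order, the extension $\AJ(Z_\zeta)$ is crystalline and
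$$
I(Z_\zeta)=\pm F(\zeta) \quad \text{in } \Kbar/K,
$$
with a sign independent of $\zeta$.
\end{proposition}

\begin{proof}
Let $L=K(\zeta)$. Let $B'$ be the union of the fibers $X^r_{s_i}$ for $1 \leq i \leq l$, and let $B=X^r_{s_\zeta} \sqcup B'$. By \S\ref{subsec:model}(a), this is a closed subscheme of $Y_{\cO_L}$ that is smooth over $\cO_L$, and its special fiber $B_0$ does not depend on $\zeta$. In \'etale cohomology we have an exact sequence
$$
0 \to H^{2r}(B)/\mathrm{im}\,H^{2r}(Y) \to H^{2r+1}(Y,B) \to M \to 0.
$$
The cycle $Z_\zeta$ is supported on $B$. Pairing with it defines a map from the first term to $\Q_p(-r)$. Up to a universal sign, $\AJ(Z_\zeta)$ is the pushout of the sequence along this map; this is dual to the description by cohomology with supports in \cite[\S 9]{Jannsen}. In particular $\AJ(Z_\zeta)$ is crystalline, and we can compute $I(Z_\zeta)$ by comparing two lifts of $\Omega$ to $H^{2r+1}_\dR(Y_L,B_L)$.

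Let $U \subset Y_K^{\mathrm{an}}$ be the inverse image of $D$ in $X^r$. It is the tube of $X_0^r$ in $Y$. Therefore $H^\bullet_\rig(Y_0,B_0/K)$ is the cohomology of the mapping fiber of
$$
R\Gamma_\dR(Y_K^{\mathrm{an}}) \to R\Gamma_\dR(U) \oplus R\Gamma_\dR(B_K'^{\,\mathrm{an}}),
$$
and the map in (iii) is given by restriction from $U$ to the fiber over $s_\zeta$. We represent these complexes by functorial resolutions of the de Rham complex, and write cocycles of the mapping fiber as triples.

Restriction to a fiber is an isomorphism on the de Rham cohomology of $U$, and $\Omega$ vanishes on the fibers. So $\Omega|_U=d\beta$ for a cochain $\beta$ of degree $2r$ defined over $K$. The image of $\beta$ in the relative de Rham complex of $U/D$ is closed, and defines a section $\nu$ of $\cH^{2r}_\dR(X^r/S)$ over $D$. The Gauss--Manin connection is the connecting homomorphism of
$$
0 \to \Omega^1_D \otimes \Omega^{\bullet-1}_{U/D} \to \Omega^\bullet_U \to \Omega^\bullet_{U/D} \to 0,
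$$
so \eqref{eq:Omega} gives $\nabla \nu=\eta \otimes \omega^{\otimes r}$. Put $F=\langle \nu,x^{\otimes r}\rangle$, where the brackets denote the intersection pairing on the fibers. Since $x$ is horizontal, Proposition \ref{prop:coordinate} gives
$$
dF=Q(x,\omega)^r\,\eta=(\log q)^r\,u^r\eta,
$$
which is \eqref{eq:dF}.

The cocycle $(\Omega,\beta,0)$ is defined over $K$, so by (iii) its restriction is a lift of $\Omega$ that lies in $D_\cris$. The cocycle $(\Omega,0,0)$ for the pair $(Y_L,B_L)$ is a lift that lies in $F^{2r+1}$. Their difference is the image of $\nu(\zeta) \in H^{2r}_\dR(X^r_{s_\zeta})$. By Lemma \ref{lemma:lift} and \eqref{eq:Zzeta}, pairing with $Z_\zeta$ sends it to $\langle \nu(\zeta),x(\zeta)^{\otimes r}\rangle=F(\zeta)$.
\end{proof}

\section{Ranks of groups of Noether--Lefschetz cycles}\label{sec:ranks}

It remains to show that the numbers $F(\zeta)$ span a large space. We first check that $g$ is not constant, and then study $F(\zeta)$ through the measure attached to $g$.

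\subsection{Values at roots of unity}

\begin{lemma}\label{lemma:nonconstant}
The function $g$ is not constant.
\end{lemma}

\begin{proof}
Let $w=Q(x,\omega)=u\log q$. Then $dq/q=d(w/u)$, so the definition of $g$ reads
$$
u^{r+2}\eta=g \cdot (u\,dw-w\,du) \quad \text{in } K[[t]]\,dt.
$$
Choose a field embedding $K \to \C$. The family obtained by base change satisfies Hypothesis \ref{hyp}, and $\eta$ remains non--zero, because $A \to K$ is injective. The formal horizontal sections $e$ and $x$ solve a linear differential equation that is regular at $s_0$, so they converge in a complex neighbourhood of $s_0$. The lemma now follows from Proposition \ref{prop:monodromy}.
\end{proof}

\begin{proposition}\label{prop:span}
There is an integer $j \geq 0$ with the following property. For all large $n$, the differences $F(\zeta)-F(\zeta')$, with $\zeta$ and $\zeta'$ of order $p^n$, span a $K$--subspace of $\Kbar/K$ of dimension at least $(p-1)p^{n-j-2}$.
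\end{proposition}

\begin{proof}
The ring $\cO[[q-1]]$ is the ring of $\cO$--valued measures on $\Z_p$. Write
$$
g(q)=\int_{\Z_p} q^a\,d\mu(a).
$$
By Lemma \ref{lemma:nonconstant}, $\mu$ is not supported at $0$. Let $j$ be the least integer such that the restriction $\mu_1$ of $\mu$ to $p^j\Z_p^\times$ is non--zero. Then $\mu-\mu_1$ is supported on $p^{j+1}\Z_p$.

We integrate \eqref{eq:dF} for each of the two parts. The contribution of $\mu-\mu_1$ is the pullback of an analytic one--form on $D$ under $q \mapsto q^{p^{j+1}}$. For $\mu_1$ we integrate by parts. This gives
$$
F(q)=\sum_{i=0}^r (-1)^i \frac{r!}{(r-i)!}(\log q)^{r-i}\int a^{-i-1}q^a\,d\mu_1(a)+F_2(q^{p^{j+1}}),
$$
with $F_2$ analytic on $D$ and defined over $K$. At a root of unity only the term $i=r$ of the sum survives. So there is a non--zero bounded $K$--valued measure $\mu'$ on $\Z_p^\times$ such that
\begin{equation}\label{eq:Fzeta}
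F(\zeta)=\int_{\Z_p^\times}\zeta^{p^j a}\,d\mu'(a)+F_2(\zeta^{p^{j+1}}).
\end{equation}

Let $\zeta$ have order $p^n$, with $N=n-j \geq 2$. By \eqref{eq:Fzeta}, the number $\alpha=F(\zeta)$ lies in $K(\zeta^{p^j})$. This field has Galois group $\Delta=(\Z/p^N)^\times$ over $K$, and $b \in \Delta$ sends $\alpha$ to $F(\zeta^b)$. Let $\chi: \Delta \to \Kbar^\times$ be a character of conductor $p^N$. The last term of \eqref{eq:Fzeta}, evaluated at $\zeta^b$, depends only on $b$ modulo $p^{N-1}$. Hence
\begin{equation}\label{eq:Mellin}
\sum_{b \in \Delta}\chi(b)^{-1}F(\zeta^b)=\Big(\sum_{b \in \Delta}\chi(b)^{-1}\zeta^{p^jb}\Big)\int_{\Z_p^\times}\chi\,d\mu'.
\end{equation}
The first factor on the right is the Gauss sum of a primitive character, and is non--zero.

Write $\Z_p^\times=\mathbb{F}_p^\times \times (1+p\Z_p)$. For each character $\psi$ of $\mathbb{F}_p^\times$ there is a series $\Lambda_\psi \in \cO[[T]][1/p]$ such that
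$$
\int \chi\,d\mu'=\Lambda_\psi(\chi(1+p)-1)
$$
whenever $\chi$ restricts to $\psi$. As $\mu' \neq 0$, some $\Lambda_\psi$ is non--zero, and it has finitely many zeros by Weierstrass preparation. For large $N$, it follows that \eqref{eq:Mellin} is non--zero for all the $(p-1)p^{N-2}$ characters of conductor $p^N$ that restrict to $\psi$.

Let $P$ be the $K$--span of the differences of conjugates of $\alpha$. It is stable under $\Delta$, and it injects into $\Kbar/K$ because its elements have trace zero. For each of the characters just found, the element
$$
\sum_{b \in \Delta}\chi(b)^{-1} \otimes (F(\zeta^b)-F(\zeta)) \in \Kbar \otimes_K P
$$
lies in the $\chi$--eigenspace for the action of $\Delta$ on $P$. It is non--zero, since its image under multiplication is \eqref{eq:Mellin}. Thus $\dim_K P \geq (p-1)p^{N-2}$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:rank}]
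We work over $\Kbar$, as in \S\ref{subsec:model}. For $\zeta$ and $\zeta'$ of order $p^n$, the cycle
$$
Z_\zeta-Z_{\zeta'}=p^{-nr}\left(Z(s_\zeta,\xi_\zeta)-Z(s_{\zeta'},\xi_{\zeta'})\right)
$$
defines an element of $G(p^{2n}m_0)$, by Lemma \ref{lemma:lift}. By Proposition \ref{prop:formula}, the invariant $I$ is defined on all rational combinations of these cycles, and
$$
I(Z_\zeta-Z_{\zeta'})=\pm(F(\zeta)-F(\zeta')).
$$
By Lemma \ref{lemma:alg}, it factors through their span in $\Griff_r(Y)$. Elements of $\Kbar/K$ that are independent over $K$ are independent over $\Q$. So Proposition \ref{prop:span} gives
$$
\dim_\Q G(p^{2n}m_0) \geq (p-1)p^{n-j-2}
$$
for all large $n$. This proves Theorem \ref{thm:rank}, and hence Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Blowing up a point or a smooth curve does not change $\Griff_1$ of a threefold, so we may assume that the Iitaka fibration is a morphism. Its general fiber has Kodaira dimension zero. It has positive geometric genus by adjunction, since $p_g(Y)>0$. So it is birational to a K3 surface or an abelian surface, and has $p_g=1$. By the Torelli theorems for these surfaces, the period map is not constant. Theorem \ref{thm:main} now applies to the smooth part of the fibration.

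(ii) Take $X=\mathcal{E}_1 \times_S \mathcal{E}_2$. The line bundle $\cL$ is the tensor product of the Hodge bundles of $\mathcal{E}_1$ and $\mathcal{E}_2$. It is stable under $\nabla$ only if both factors are, that is, only if both elliptic schemes are isotrivial. So Hypothesis \ref{hyp} holds.
\end{proof}

\end{document}
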